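\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\diver}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hm}{\mathcal{H}^{n-1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{The fractional Laplacian in arbitrary domains:\\ comparison with harmonic measure and the converse to Dahlberg's theorem}
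\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^n$ be any open set, $G_s$ its Green function for $(-\Delta)^s$, and $\Phi_s$ the fundamental solution. We prove that $(G_s/\Phi_s)^{1/s}$ is pointwise nonincreasing in $s$, up to and including $s=1$ when $n\ge3$. As a consequence, $s$-harmonic measure is bounded below and above in terms of the classical harmonic measures of $\Omega$ and of its exterior. The case of approximate equality gives two converses to the fractional Dahlberg theorem. First, the nondegenerate boundary points at which $G_s^{1/s}$ and $G_t^{1/t}$ are comparable, for two orders $s\ne t$, form a rectifiable set. Second, so do the points at which the $s$-harmonic measures of two disjoint open sets both have positive $(n-s)$-dimensional density. Under a two-sided corkscrew condition, either property characterizes tangent points almost everywhere. An example shows that one order and one side are not enough. The main new step is a sharp, dimension-free differential Harnack inequality for the Caffarelli--Silvestre extension.
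\end{abstract}

\section{Introduction}

The relation between harmonic measure and the geometry of the boundary has been studied in two opposite directions. In the first, geometry yields estimates. Dahlberg's theorem \cite{Dah77} states that harmonic measure and surface measure are mutually absolutely continuous in a Lipschitz domain. In particular, a small ball of radius $r$ centered at a typical boundary point has harmonic measure comparable to $r^{n-1}$. In the second, estimates force geometry. In an arbitrary domain, harmonic measure is rectifiable on any set of finite $\Hm$-measure where it is absolutely continuous \cite{AHM16}. Likewise, the harmonic measures of two disjoint domains can be mutually absolutely continuous only on a set that is essentially rectifiable \cite{BCGJ89,AMT17,AMTV19}.

For the fractional Laplacian $(-\Delta)^s$, $0<s<1$, the first direction was recently opened by Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR26}. They proved a reverse-H\"older inequality for $s$-harmonic measure in Lipschitz domains and solved the exterior Dirichlet problem in $L^2$; see \cite{MY26a,MY26b} for later developments in the same class of domains. Their work identifies $r^{n-s}$ as the natural size of the $s$-harmonic measure of a boundary ball. Its proof runs parallel to the classical one, and it needs the boundary to be a graph. In general open sets the main available tool is the boundary Harnack principle \cite{BKK08}, which compares two solutions of the same equation but does not determine their size. This leaves two questions:
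\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Can $s$-harmonic measure be estimated by classical harmonic measure, with no assumption on the domain?}
\item \emph{Does the size of $s$-harmonic measure force the boundary to be rectifiable?}
\end{enumerate}
We answer both.

\bigskip

Throughout, $n\ge2$. Given an open set $\Omega\subset\R^n$ and a pole $x_0\in\Omega$, we write $G_s$ and $\omega_s$ for the Green function and the harmonic measure of $(-\Delta)^s$, and $\Phi_s(x)=\kappa_{n,s}|x|^{2s-n}$ for the fundamental solution. We set $\delta=\dist(\cdot,\partial\Omega)$ and
\begin{equation*}
 g_s\coloneqq\frac{G_s}{\Phi_s(\cdot-x_0)},\qquad \Theta_s(\xi,r)\coloneqq\frac{\omega_s(B_r(\xi))}{r^{n-s}}.
\end{equation*}
The order $1$ refers to the Laplacian. It is allowed in the theorems only if $n\ge3$; for the plane, see Remark \ref{rmk:plane}. For two open sets $\Omega^\pm$ with poles $x^\pm$ we add the superscript $\pm$. A set is called \emph{rectifiable} if it is covered by countably many Lipschitz images of $\R^{n-1}$.

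\subsection{Main results and relation to previous work}

Our first result compares Green functions of different orders.

\begin{thm}[Monotonicity in the order]\label{thm:mono}
Let $\Omega\subset\R^n$ be any open set, $x_0\in\Omega$, and $0<s<t\le1$. Then
\begin{equation}\label{eq:mono}
 g_t^{1/t}\le g_s^{1/s}\qquad\text{in }\Omega\setminus\{x_0\}.
\end{equation}
Moreover, $|x-x_0|^{2-n}g_s^{1/s}$ is superharmonic, in the classical sense, in $\Omega\setminus\{x_0\}$.
\end{thm}

Equivalently, if $u_s(x)$ is the probability that the isotropic $2s$-stable process started at $x$ never hits a given compact set, then $u_s(x)^{1/s}$ is nonincreasing in $s$. Subordination only gives $u_t\le u_s$, which loses a power of $\delta$ already in a ball. In contrast, both sides of \eqref{eq:mono} are comparable to $\delta$ near a smooth boundary, so the exponents are optimal. The closest earlier results that we know are the comparison of Dirichlet eigenvalues of different orders in \cite{ChS05} and the study of the dependence on $s$ in cones in \cite{TTV18}. Superharmonicity of a different function, the fractional ground state, is the subject of \cite{DFGP26}.

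In terms of measures, we obtain the following answer to question (i).

\begin{thm}[Comparison of harmonic measures]\label{thm:transfer}
Let $\Omega^\pm\subset\R^n$ be disjoint open sets, and let $0<s<t\le 1$. If $M^{-1}\le|\xi-x^\pm|\le M$ and $0<r<1/(8M)$, then
\begin{equation}\label{eq:transfer}
 \frac1C\,\frac{|B_r(\xi)\setminus\Omega^+|}{r^n}\,\Theta_t^+(\xi,r)^{s/t}\le\Theta_s^+(\xi,r)\le C\,\Theta_t^-(\xi,r)^{-s/t},
\end{equation}
where $C$ depends only on $n,s,t$ and $M$.
\end{thm}

Thus, taking $t=1$, a lower bound for classical harmonic measure gives a lower bound for $s$-harmonic measure on the same side, and an upper bound on the opposite side.

We turn to question (ii). We call $\xi\in\partial\Omega$ a \emph{thick point} if
\begin{equation*}
 \limsup_{r\to0}\frac{|B_r(\xi)\setminus\Omega|}{r^n}>0\qquad\text{and}\qquad\limsup_{\Omega\ni x\to\xi}\frac{\delta(x)}{|x-\xi|}>0.
\end{equation*}
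This only asks each side to be visible along some sequence of scales.

\begin{thm}[Converse to Dahlberg's theorem]\label{thm:converse}
The following sets are rectifiable.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Two orders.)} For any open set $\Omega$ and $0<s<t\le1$, the set of thick points $\xi\in\partial\Omega$ such that
\begin{equation}\label{eq:two-orders}
 \liminf_{\Omega\ni x\to\xi}\frac{G_s(x)^{1/s}}{G_t(x)^{1/t}}<\infty.
\end{equation}
\item \textup{(Two phases.)} For any disjoint open sets $\Omega^\pm$ and $0<s<1$, the set of $\xi\in\partial\Omega^+\cap\partial\Omega^-$ such that
\begin{equation}\label{eq:two-phases}
 \limsup_{r\to0}\,\min\{\Theta_s^+(\xi,r),\Theta_s^-(\xi,r)\}>0.
\end{equation}
\end{enumerate}
\end{thm}

No connectedness is assumed, and nothing is assumed on the dimension of the boundary. In (a), no rate of decay is prescribed for either Green function. Some nondegeneracy is needed there: if $s<t<1/2$, then $\Omega^c$ may be polar for both orders and still have dimension greater than $n-1$.

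Part (b) is a nonlocal counterpart of the two-phase theorems in \cite{BCGJ89,AMT17,AMTV19}. Since $\omega_s^\pm$ are spread over the complements of $\Omega^\pm$, densities take the place of mutual absolute continuity. In form, (b) is closest to the rectifiability of the set where the classical Alt--Caffarelli--Friedman limit is positive \cite{AKN22,FTV23}. Fractional formulas of Alt--Caffarelli--Friedman type go back to \cite{TVZ14}. Our proof uses neither such formulas nor singular integrals.

Under a standard thickness hypothesis, the two conditions characterize the same set. We say that $\Omega$ satisfies the \emph{two-sided corkscrew condition} if, for all $\xi\in\partial\Omega$ and $r<r_0$, both $B_r(\xi)\cap\Omega$ and $B_r(\xi)\setminus\overline\Omega$ contain a ball of radius $c_0r$. A point $\xi$ is a \emph{tangent point} of the pair $\Omega^\pm$ if there is a unit vector $\nu$ such that, for every $\eta>0$, the cones $\{\pm\nu\cdot(x-\xi)>\eta|x-\xi|\}$ lie in $\Omega^\pm$ near $\xi$.

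\begin{thm}[Characterization of tangent points]\label{thm:char}
Let $\Omega=\Omega^+$ satisfy the two-sided corkscrew condition, let $\Omega^-=\R^n\setminus\overline\Omega$, and let $0<s<t<1$. For $\Hm$-a.e.\ $\xi\in\partial\Omega$, the following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\xi$ is a tangent point;
\item $\omega_s^+(B_r(\xi))\approx\omega_s^-(B_r(\xi))\approx r^{n-s}$ as $r\to0$, with constants depending on $\xi$;
\item the two-phase condition \eqref{eq:two-phases} holds;
\item the two-order condition \eqref{eq:two-orders} holds.
\end{enumerate}
\end{thm}

The implications from (a) are short deductions from the classical theorem of Dahlberg. The substance of the result is the converse. In view of \cite{AHM16}, one might expect a single order and a single side to suffice. This is false for every $s<1$.

\begin{prop}\label{prop:example}
For every $s\in(0,1)$ there are a bounded open set $\Omega$, a pole $x_0$, and a compact set $K\subset\partial\Omega$ of thick points, of Hausdorff dimension greater than $n-1$, such that $\omega_s(B_r(\xi))\approx r^{n-s}$ uniformly for $\xi\in K$ and small $r$.
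\end{prop}

\subsection{Ideas of the proof}

An inversion at the pole turns $g_s$ into the escape probability of a compact set. Let $U(x,y)$ be its Caffarelli--Silvestre extension. Everything rests on the inequality
\begin{equation}\label{eq:harnack}
 |\nabla U|^2\le\frac{2s}{y}\,U\,\partial_yU\qquad\text{in }\{y>0\}.
\end{equation}
This is a differential Harnack inequality in the spirit of Li and Yau \cite{LY86}, with equality for the model solution $H$ of any half-space. We prove it by showing that $U/H$ is monotone under rotations about the edge of that half-space.

Inequality \eqref{eq:harnack} says exactly that $U^{t/s}$ is a supersolution of order $t$, which gives Theorem \ref{thm:mono}. It also says that $y^{2s}/U$ is a supersolution for the complementary set. In both cases the equation fails by an amount comparable to the defect $D$ in \eqref{eq:harnack}. We show that the ratio between the supersolution and the true solution grows by a factor $1+cD$ from each scale to the next. Hence either hypothesis of Theorem \ref{thm:converse} forces
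\begin{equation*}
 \int_0^1D(\xi,\tau)\,\frac{d\tau}{\tau}<\infty.
\end{equation*}

Finally, $U$ is within $\sqrt D$ of a half-space solution at each scale. The hypersurfaces $\{x:y\partial_yU=sU\}$ therefore move with speed $O(\sqrt D)$ as $y$ varies, and they have curvature $O(\sqrt D/y)$. The resulting flow distorts distances at the integrable rate $D/y$, and it parametrizes the set in question. This last step is a continuous version of the square-summable Reifenberg constructions in \cite{Tor95,DT12}.

\subsection{Some applications of the theory}

Let $\Gamma$ be a cone that is a Lipschitz epigraph. By \cite{BB04}, there is a positive $s$-harmonic function in $\Gamma$ that vanishes outside $\Gamma$ and is homogeneous of some degree $\gamma_s(\Gamma)$. This exponent governs regularity at corners.

\begin{cor}\label{cor:cones}
Unless $\Gamma$ is a half-space, $s\mapsto\gamma_s(\Gamma)/s$ is strictly increasing on $(0,1)$.
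\end{cor}

Theorem \ref{thm:mono} also makes deep results on classical harmonic measure available in the nonlocal setting. For instance, Wolff's theorem \cite{Wol93} gives a Hopf lemma in every planar domain.

\begin{cor}\label{cor:hopf}
Let $\Omega\subset\R^2$ be bounded, open and connected. For $\omega_1$-a.e.\ $\xi\in\partial\Omega$ and every $s\in(0,1)$,
\begin{equation*}
 \limsup_{\Omega\ni x\to\xi}\frac{G_s(x)}{|x-\xi|^s}>0.
\end{equation*}
\end{cor}

\subsection{Organization of the paper}

Section \ref{sec:prelim} recalls the potential theory that we need. Section \ref{sec:harnack} proves \eqref{eq:harnack}. Theorems \ref{thm:mono} and \ref{thm:transfer} are proved in Section \ref{sec:comparison}, and Theorems \ref{thm:converse} and \ref{thm:char} in Section \ref{sec:rect}. Section \ref{sec:last} contains the proofs of the corollaries and the example.

\section{Preliminaries}\label{sec:prelim}

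\subsection{Some basic notation}

We write $X=(x,y)$ for points of $\HH=\R^n\times(0,\infty)$, identify $\R^n$ with $\{y=0\}$, and let $e_y$ be the vertical unit vector. We set $Q_r(\xi)=B_r(\xi)\times(0,r)$ and $Q_r=Q_r(0)$. The hyperbolic distance, associated with $|dX|/y$, is denoted by $d_\HH$. Unless stated otherwise, constants depend only on $n$ and on the orders involved. The extension operator of \cite{CS07} is
\begin{equation*}
 L_s=\Delta+\frac{1-2s}{y}\,\partial_y .
\end{equation*}
A function on $\HH$ is \emph{even at} $x\in\R^n$ if it extends near $(x,0)$ to a smooth function that is even in $y$.

\begin{lem}\label{lem:max}
Let $0<s<1$, let $T\subset\HH$ be bounded and open, and let $Z\in C^2(T)$ satisfy $L_sZ\le0$. Suppose that at each point of $\partial T$ either $\liminf Z\ge0$, or the point is the center $(x,0)$ of a half-ball contained in $T$ and $Z$ is even at $x$. Then $Z\ge0$.
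\end{lem}

\begin{proof}
Take $h$ with $T\subset\{y<h\}$. The function $Z_\eps=Z+\eps(h^{2s}-y^{2s})$ is a supersolution, so its lower semicontinuous extension attains its minimum on $\partial T$. A negative minimum would be attained at a point of the second kind. There $Z_\eps(x,y)=Z_\eps(x,0)-\eps y^{2s}+O(y^2)$, which is impossible. Now let $\eps\to0$.
\end{proof}

\subsection{Escape functions and Green functions}

The facts in this subsection are classical; see \cite[Chapters II and IV]{Lan72} and \cite{CS07}.

\paragraph{Escape functions.} Let $E\subset\R^n$ be compact, let $0<s<1$, and let $\mu$ be the Riesz equilibrium measure of $E$. The \emph{escape function} of $E$ of order $s$ is
\begin{equation}\label{eq:U}
 U(X)=1-\int_E|X-w|^{2s-n}\,d\mu(w),\qquad u=U(\cdot,0).
\end{equation}
We have $0\le u\le1$ everywhere and $u=0$ a.e.\ on $E$. In $\HH$, we have $0<U\le1$, $L_sU=0$, and
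\begin{equation}\label{eq:poisson}
 U(X)=p_{n,s}\int_{\R^n}\frac{y^{2s}u(w)}{|X-w|^{n+2s}}\,dw,\qquad \partial_yU(X)=(n-2s)\int_E\frac{y\,d\mu(w)}{|X-w|^{n+2-2s}}.
\end{equation}
In particular, $U$ is even at each point outside $E$, and $U/y^{2s}$ is even and positive at each interior point of $E$. If $E_j$ are smooth compact sets decreasing to $E$, then their escape functions are continuous in $\overline\HH$, vanish on $E_j$, and increase to $U$ in $\HH$.

\paragraph{Green functions.} Let $\iota(X)=x_0+(X-x_0)/|X-x_0|^2$, and let $U$ and $\mu$ be associated with the compact set $E=\iota(\Omega^c)\cup\{x_0\}$. The construction of balayage by inversion, due to M.~Riesz, gives
\begin{equation}\label{eq:kelvin}
 g_s=u\circ\iota\quad\text{in }\Omega\setminus\{x_0\},\qquad d\omega_s(w)=|w-x_0|^{n-2s}\,d(\iota_\#\mu)(w).
\end{equation}
The extension of $G_s$ to $\HH$ is
\begin{equation*}
 \G_s(X)\coloneqq\Phi_s(X-x_0)\,U(\iota X)=\Phi_s(X-x_0)-\int\Phi_s(X-w)\,d\omega_s(w).
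\end{equation*}

\paragraph{Comparison principle.} The following terminology lets us ignore irregular boundary points.

\begin{defn}
Let $Q=B\times(0,h)$ be a cylinder over a ball, and let $E\subset\R^n$ be closed. A \emph{supersolution of order $s$ relative to $E$} is a function $W\in C^2(Q)$ with $W\ge0$ and $L_sW\le0$ that is even at each point of $B\setminus E$. A \emph{solution of order $s$ relative to $E$} is an increasing limit of functions $0\le U_j\in C(\overline Q)$ with $L_sU_j=0$, each of which vanishes on a closed set containing $E$ and is even at the other points of $B$.
\end{defn}

The escape function of $E$ is a solution relative to $E$. Likewise, $\G_s$ is a solution relative to $\Omega^c$ if $x_0\notin\overline B$. Applying Lemma \ref{lem:max} to $W-U_j$, we obtain the following.

\begin{lem}\label{lem:comp}
Let $U$ be a solution and $W$ a supersolution in $Q$, of the same order and relative to the same set. If $\liminf(W-U)\ge0$ on the top and on the closed lateral side of $Q$, then $W\ge U$ in $Q$.
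\end{lem}

\section{A sharp differential Harnack inequality}\label{sec:harnack}

In this section $U$ is the escape function of order $s$ of a compact set $E$. We define
\begin{equation*}
 \bv\coloneqq\frac ys\,\nabla\log U-e_y,\qquad D\coloneqq1-|\bv|,\qquad b\coloneqq\bv\cdot e_y=\frac{y\,\partial_yU}{sU}-1 .
\end{equation*}
We call $D$ the \emph{defect} and $b$ the \emph{slope}. Inequality \eqref{eq:harnack} is equivalent to $|\bv|\le1$.

\subsection{The inequality and its stability}

The models are indexed by nonzero affine functions $\ell$ on $\R^n$, up to positive multiples. If $|\nabla\ell|=1$, we set
\begin{equation*}
 H_\ell=\Big(\frac{\sqrt{\ell^2+y^2}+\ell}{2}\Big)^s,
\end{equation*}
which is the extension of $\ell_+^s$. We also set $H_1=1$ and $H_{-1}=y^{2s}$. In all cases $L_sH_\ell=0$, and
\begin{equation*}
 \bv_\ell\coloneqq\frac ys\,\nabla\log H_\ell-e_y=\frac{(y\nabla\ell,\,-\ell)}{\sqrt{y^2|\nabla\ell|^2+\ell^2}}.
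\end{equation*}
At any fixed point, $\bv_\ell$ ranges over all unit vectors as $\ell$ varies. Hence, setting $q_\ell\coloneqq1-\bv\cdot\bv_\ell$, we have $D=\min_\ell q_\ell$.

\begin{thm}\label{thm:harnack}
We have $|\bv|\le1$ in $\HH$. Moreover, for every $\ell$ and $A>0$,
\begin{equation}\label{eq:q-harnack}
 q_\ell(X')\le C\,q_\ell(X)\qquad\text{if }d_\HH(X,X')\le A,
\end{equation}
where $C$ depends only on $n,s$ and $A$.
\end{thm}

\begin{proof}
It suffices to prove $q_\ell\ge0$ and \eqref{eq:q-harnack} for nonconstant $\ell$, since constant $\ell$ are obtained as limits. After a rigid motion, $\ell=x_1$. Write $x_1=\varrho\cos\theta$, $y=\varrho\sin\theta$ with $\theta\in(0,\pi)$, and $x''=(x_2,\dots,x_n)$. Then
\begin{equation*}
 H_\ell=\varrho^s\cos^{2s}\tfrac\theta2,\qquad H_{-\ell}=\varrho^s\sin^{2s}\tfrac\theta2,\qquad \bv_\ell=(\sin\theta\,e_1,-\cos\theta),\qquad\partial_\theta=-\varrho\,\bv_\ell\cdot\nabla.
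\end{equation*}

\smallskip\noindent\textbf{Step 1:} We derive a linear equation. The quotient $f=U/H_\ell$ satisfies $\diver(y^{1-2s}H_\ell^2\nabla f)=0$, and the weight factorizes:
\begin{equation*}
 y^{1-2s}H_\ell^2=2^{1-2s}\varrho\,m(\theta),\qquad m(\theta)=\sin^{1-2s}\tfrac\theta2\,\cos^{1+2s}\tfrac\theta2.
\end{equation*}
Therefore
\begin{equation*}
 f_{\varrho\varrho}+\frac2\varrho f_\varrho+\frac{(mf_\theta)_\theta}{\varrho^2m}+\Delta_{x''}f=0 .
\end{equation*}
Applying $m\,\partial_\theta$, we find that $\psi\coloneqq mf_\theta$ satisfies
\begin{equation}\label{eq:psi}
 \Delta\psi+\frac1\varrho\,\psi_\varrho-\frac{m'}{\varrho^2m}\,\psi_\theta=0\qquad\text{in }\HH.
\end{equation}
There is no term of order zero. Since $m'/m=(\cos\theta-2s)/\sin\theta$, the drift in \eqref{eq:psi} has length at most $4/y$. Next, $y\nabla\log f=s(\bv-\bv_\ell)$ gives $\partial_\theta\log f=sq_\ell/\sin\theta$, and so
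\begin{equation}\label{eq:psi-q}
 \psi=\frac{s\,U\,q_\ell}{2H_{-\ell}}.
\end{equation}

\smallskip\noindent\textbf{Step 2:} We prove $\psi\ge0$. Convolution in $x$ with a standard mollifier preserves positivity and the form \eqref{eq:U}, and the mollified functions converge to $U$ locally smoothly in $\HH$. So we may assume in this step that $\mu$ has a smooth, compactly supported density. Then $|\nabla_xU|\le C$ and $0\le\partial_yU\le Cy^{2s-1}$ in $\HH$, and $|\nabla U|\le C|X|^{2s-n-1}$ for large $|X|$, with $C$ depending on $\mu$. Consequently, $y^{1-s}|\nabla U|\to0$ uniformly as $y\to0$ or $|X|\to\infty$. Now
\begin{equation*}
 s\,U q_\ell=s(1-\cos\theta)U-y\sin\theta\,\partial_1U+y\cos\theta\,\partial_yU\ge-4y\sin\tfrac\theta2\,|\nabla U|.
\end{equation*}
Here we used $U\ge0$ and $\partial_yU\ge0$, and that both $\sin\theta$ and $-\cos\theta$ are at most $2\sin\frac\theta2$. Since $1/\varrho\le2\sin\frac\theta2/y$, formula \eqref{eq:psi-q} yields
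\begin{equation*}
 \psi\ge-2y\,\varrho^{-s}\sin^{1-2s}\tfrac\theta2\,|\nabla U|\ge-4y^{1-s}|\nabla U|.
\end{equation*}
Thus $\liminf\psi\ge0$ on $\partial\HH$ and at infinity. The maximum principle for \eqref{eq:psi} gives $\psi\ge0$, that is, $q_\ell\ge0$. As $\ell$ is arbitrary, $|\bv|\le1$.

\smallskip\noindent\textbf{Step 3:} By the bound on the drift, the classical Harnack inequality gives $\psi(X')\le C\psi(X)$ when $d_\HH(X,X')\le A$, uniformly in $\ell$. The same holds for $U$ and $H_{-\ell}$, because their logarithms have gradient at most $2s/y$. Hence \eqref{eq:q-harnack} follows from \eqref{eq:psi-q}.
\end{proof}

We say that $\ell$ is \emph{optimal} at $X_0$ if $q_\ell(X_0)=D(X_0)$, that is, if $\bv(X_0)=|\bv(X_0)|\,\bv_\ell(X_0)$.

\begin{lem}\label{lem:stability}
Let $\ell$ be optimal at $X_0$. At all points within hyperbolic distance $A$ of $X_0$,
\begin{equation*}
 D\le C\,D(X_0),\qquad\sum_{k=0}^2y^k\,|\nabla^k(\bv-\bv_\ell)|\le C\sqrt{D(X_0)},
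\end{equation*}
where $C$ depends only on $n,s$ and $A$.
\end{lem}

\begin{proof}
On the hyperbolic ball of radius $A+1$, we have $D\le q_\ell\le CD(X_0)$ by \eqref{eq:q-harnack}. Since $|\bv|\le1=|\bv_\ell|$, we also have $|\bv-\bv_\ell|^2\le2q_\ell$. Hence $|y\nabla\log(U/H_\ell)|\le C\sqrt{D(X_0)}$ on that ball. With $a=U(X_0)/H_\ell(X_0)$, this gives $|U-aH_\ell|\le C\sqrt{D(X_0)}\,U(X_0)$. Since $L_s(U-aH_\ell)=0$, interior estimates give the corresponding bounds for derivatives up to order three, and the claim follows.
\end{proof}

\subsection{Basic estimates}

\begin{lem}\label{lem:basic}
Let $\xi\in\R^n$ and $r>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In $Q_{2r}(\xi)$, we have $c\,(y/r)^{2s}U(\xi,r)\le U\le C\,U(\xi,r)$.
\item For every Borel set $S\subset B_r(\xi)$,
\begin{equation*}
 c\,r^{-2s}|S\cap E|\,U(\xi,r)\le\mu(S)\le C\,r^{n-2s}\,(1+b(\xi,r))\,U(\xi,r).
\end{equation*}
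In particular, $1+b(\xi,r)\ge c\,r^{-n}|E\cap B_r(\xi)|$.
\item If $\dist(\xi,E)\ge r$, then $1+b(\xi,y)\le C(y/r)^{2-2s}$ for $y\le r$, and $u(\xi)\ge c\,U(\xi,r)$.
\item If $B_r(\xi)\setminus E$ contains a ball of radius $\kappa r$, then $1-b(\xi,r)\ge c(\kappa)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{thm:harnack}, $|y\nabla\log U|\le2s$ and $0\le y\,\partial_y\log U\le2s$. This gives (i).

The upper bound in (ii) follows from \eqref{eq:poisson}, since $y\,\partial_yU=s(1+b)U$. For the lower bound, note that $y^{1-2s}\partial_yU$ is a constant multiple of the convolution of $\mu$ with a radially decreasing approximate identity. It therefore converges a.e.\ to $c\mu'$, where $\mu'$ is the density of the absolutely continuous part of $\mu$. Since $u=0$ a.e.\ on $E$, we get $U(w,y)/y^{2s}\to c\mu'(w)/(2s)$ for a.e.\ $w\in E$. By (i), $\mu'\ge c\,r^{-2s}U(\xi,r)$ a.e.\ on $E\cap B_r(\xi)$.

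In (iii), we have $|(\xi,y)-w|\ge|(\xi,r)-w|/\sqrt2$ for $w\in E$. Hence, by \eqref{eq:poisson} and (i),
\begin{equation*}
 y\,\partial_yU(\xi,y)\le C(y/r)^2\,r\,\partial_yU(\xi,r)\le C(y/r)^2U(\xi,r)\le C(y/r)^{2-2s}U(\xi,y).
\end{equation*}
This is the first claim. The second follows by integrating $\partial_y\log U$ over $(0,r)$.

In (iv), let $x$ be the center of the ball. By (iii), $b(x,\eta\kappa r)\le0$ for a small constant $\eta$. Since $1-b=q_\ell$ for $\ell\equiv-1$, we conclude by \eqref{eq:q-harnack}.
\end{proof}

These estimates pass to Green functions. For $r\le|\xi-x_0|/4$,
\begin{equation}\label{eq:green}
 \sup_{\Omega\cap B_{2r}(\xi)}G_s\le C\,\G_s(\xi,r),\qquad c\,\frac{|B_r(\xi)\setminus\Omega|}{r^n}\,\frac{\G_s(\xi,r)}{r^s}\le\Theta_s(\xi,r)\le C\,\frac{\G_s(\xi,r)}{r^s}.
\end{equation}
Indeed, we may assume $|\xi-x_0|=1$ by scaling. Then $\iota$ is bi-Lipschitz on $B_{2r}(\xi)$, the point $\iota(\xi,r)$ is at bounded hyperbolic distance from $(\iota\xi,Cr)$, and the remaining factors in \eqref{eq:kelvin} and in $\G_s$ are comparable to $1$. So \eqref{eq:green} follows from (i) and (ii).

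\section{Comparison of Green functions}\label{sec:comparison}

\subsection{Monotonicity in the order}

\begin{lem}\label{lem:super}
Let $U$ be an escape function of order $s$, and let $s<t\le1$. Then
\begin{equation*}
 L_t\big(U^{t/s}\big)=-t(t-s)\,\frac{1-|\bv|^2}{y^2}\,U^{t/s},\qquad L_s\Big(\frac{y^{2s}}U\Big)=-2s^2\,\frac{1-|\bv|^2}{y^2}\,\frac{y^{2s}}U .
\end{equation*}
\end{lem}

\begin{proof}
For any smooth $f$, a direct computation gives
\begin{equation*}
 L_t(y^te^f)=y^te^f\Big(\Delta f+\frac{\partial_yf}y+|\nabla f|^2-\frac{t^2}{y^2}\Big).
\end{equation*}
Write $U=y^se^{s\rho}$, so that $y\nabla\rho=\bv$. The equation $L_sU=0$ becomes $\Delta\rho+\partial_y\rho/y=s(1-|\bv|^2)/y^2$. The two identities follow by taking $f=t\rho$ with order $t$, and $f=-s\rho$ with order $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Let $U_s$ and $U_t$ be the escape functions of $E=\iota(\Omega^c)\cup\{x_0\}$. By Lemma \ref{lem:basic}(iii), $u_s>0$ outside $E$. So $U_s^{t/s}$ is even at each point outside $E$, and $L_t(U_s^{t/s})\le0$ by Theorem \ref{thm:harnack} and Lemma \ref{lem:super}.

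Suppose $t<1$. Since $U_s\to1$ at infinity, Lemma \ref{lem:comp} applies to $U_s^{t/s}+\eps$ and $U_t$ in all large cylinders. Hence
\begin{equation}\label{eq:mono-ext}
 U_t\le U_s^{t/s}\qquad\text{in }\HH.
\end{equation}
Letting $y\to0$ and using \eqref{eq:kelvin}, we get \eqref{eq:mono}.

Next, $V=U_s^{1/s}$ satisfies $\Delta_xV+\partial_y^2V-\partial_yV/y\le0$. Where $V$ is even, the sum of the last two terms is $O(y^2)$. So $u_s^{1/s}$ is superharmonic outside $E$, and its Kelvin transform $|x-x_0|^{2-n}g_s^{1/s}$ is superharmonic in $\Omega\setminus\{x_0\}$. Finally, let $n\ge3$. Since $g_s\to1$ at $x_0$, the maximum principle shows that $\Phi_1(\cdot-x_0)g_s^{1/s}$ dominates the classical Green function of every smooth bounded open subset of $\Omega$ containing $x_0$. This gives \eqref{eq:mono} for $t=1$.
\end{proof}

\begin{rmk}\label{rmk:plane}
If $n=2$ and $\Omega$ is bounded, the superharmonicity of $g_s^{1/s}$ gives $G_1\le Cg_s^{1/s}$ outside a small ball around the pole, with $C$ depending on $\Omega$ and on that ball. This is enough for the proof of Theorem \ref{thm:converse}(a) with $t=1$.
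\end{rmk}

\subsection{Local comparison and the gain at each scale}

The next lemma is a boundary Harnack estimate that is uniform in $E$. The quadratic barrier in its proof is familiar from the thin obstacle problem \cite{CSS08}.

\begin{lem}\label{lem:local}
Let $U$ be a solution and $W$ a supersolution in $Q_1$, of order $t\in(0,1)$ and relative to the same set, with $U\le1$. Suppose that one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $W\ge y^{2t}$ in $Q_1$;
\item $W$ is a supersolution in $Q_2$, and $L_tW\le-1$ in $B_2\times(1,2)$.
\end{enumerate}
Then $U\le CW$ in $Q_{1/2}$.
\end{lem}

\begin{proof}
(a) Fix $z\in B_{1/2}$, and let $h=4|x-z|^2-\frac{2n}{1-t}y^2$, so that $L_th=0$. Take $C=1+\frac{2n}{1-t}$. In $B_{1/2}(z)\times(0,1)$ we have $y^2\le y^{2t}$, and so $h+CW\ge4|x-z|^2+y^{2t}$. Thus $h+CW$ is a supersolution whose lower limit is at least $1$ on the top and on the lateral side. By Lemma \ref{lem:comp}, $U\le h+CW$. Since $h\le0$ on $\{x=z\}$, the claim follows.

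(b) Let $\varphi>0$ be the first Dirichlet eigenfunction of $B_2$, with eigenvalue $\lambda$. Let $\zeta(y)$ be smooth, with $\zeta=1$ on $[0,1]$ and $\zeta(2)=0$, and set $\phi=y^{2t}e^{\lambda y^2}\zeta(y)\varphi(x)$. For $y\le1$,
\begin{equation*}
 L_t\phi=\big((3+4t)\lambda+4\lambda^2y^2\big)\phi\ge0,
\end{equation*}
while $L_t\phi\ge-C$ for $1<y<2$. Since $\phi=0$ on $\partial Q_2$ and $W\ge0$, we get $W\ge c\phi$ in $Q_2$. Hence $W\ge cy^{2t}$ in $Q_1$, and (a) applies.
\end{proof}

\begin{lem}\label{lem:product}
Let $U^\pm$ be the escape functions of order $s$ of compact sets $E^\pm$ such that $B_r(\xi)\setminus E^+\subset\interior E^-$. Then $y^{2s}/U^-$ is a supersolution relative to $E^+$ in $Q_r(\xi)$, and
\begin{equation*}
 \frac{U^+U^-}{y^{2s}}\le C\,\frac{U^+(\xi,r)\,U^-(\xi,r)}{r^{2s}}\qquad\text{in }Q_{r/2}(\xi).
\end{equation*}
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem:super}, because $U^-/y^{2s}$ is even and positive at interior points of $E^-$. By Lemma \ref{lem:basic}(i), $U^+\le CU^+(\xi,r)$ and $y^{2s}/U^-\ge cy^{2s}/U^-(\xi,r)$ in $Q_r(\xi)$. We conclude by rescaling Lemma \ref{lem:local}(a).
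\end{proof}

We apply this to disjoint open sets $\Omega^\pm$. Fix $\xi_0$ and $R$ with $x^\pm\notin B_{4R}(\xi_0)$, and let $U^\pm$ be the escape functions of $E^\pm=\overline{B_{2R}(\xi_0)}\setminus\Omega^\pm$. We claim that
\begin{equation}\label{eq:product}
 \G_s^\pm\le C\,U^\pm\qquad\text{and}\qquad U^+U^-\le C\,y^{2s}\qquad\text{in }Q_{R/2}(\xi_0),
\end{equation}
where $C$ also depends on $R$. The second bound is Lemma \ref{lem:product}. For the first, note that $|\xi_0-w|^2+R^2\ge\frac54|\xi_0-w|^2$ for $w\in E^\pm$. Together with \eqref{eq:U} and $u^\pm(\xi_0)\ge0$, this gives $U^\pm(\xi_0,R)\ge1-(5/4)^{s-n/2}>0$. Hence $U^\pm\ge cy^{2s}$ in $Q_R(\xi_0)$, by Lemma \ref{lem:basic}(i). Since $\G_s^\pm\le\Phi_s(\cdot-x^\pm)\le C$ there, Lemma \ref{lem:local}(a) applies.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Constants may now depend on $M$. We first show that
\begin{equation}\label{eq:theta-t}
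 \Theta_t^\pm(\xi,r)^{s/t}\le C\,r^{-s}\,\G_s^\pm(\xi,r).
\end{equation}
For $t<1$, this follows from \eqref{eq:green} for the order $t$ and from \eqref{eq:mono-ext}. For $t=1$, testing the equation of $G_1$ with a cutoff function gives
\begin{equation}\label{eq:classical}
 \omega_1(B_r(\xi))\le C\,r^{n-2}\sup_{\Omega\cap B_{2r}(\xi)}G_1,
\end{equation}
and we use \eqref{eq:mono} and the first bound in \eqref{eq:green}.

The lower bound in \eqref{eq:transfer} follows from \eqref{eq:green} and \eqref{eq:theta-t}. For the upper bound, take $\xi_0=\xi$ and $R=1/(4M)$ in \eqref{eq:product}. Then
\begin{equation*}
 \Theta_s^+(\xi,r)\le C\,\frac{\G_s^+(\xi,r)}{r^s}\le C\,\frac{r^s}{\G_s^-(\xi,r)}\le C\,\Theta_t^-(\xi,r)^{-s/t}.\qedhere
\end{equation*}
\end{proof}

The supersolutions of Lemma \ref{lem:super} are strict wherever $D>0$. The following proposition turns this into a gain at each scale.

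\begin{prop}\label{prop:gain}
Let $U$ be the escape function of order $t\in(0,1)$ of a compact set $E$, and let $D$ be the defect of any escape function, of any order. Let $V$ be a supersolution of order $t$ relative to $E$ in $Q_R(\xi)$ such that $L_tV\le-\kappa DV/y^2$ for some $\kappa>0$. Set $m(r)=\inf_{Q_r(\xi)}V/U$. If $m(R)>0$ and $m(r)$ stays bounded as $r\to0$, then
\begin{equation}\label{eq:dini}
 \int_0^1D(\xi,\tau)\,\frac{d\tau}\tau<\infty.
\end{equation}
\end{prop}

\begin{proof}
Let $2r\le R$. The function $W=V-m(2r)U$ is a supersolution relative to $E$ in $Q_{2r}(\xi)$. On $B_{2r}(\xi)\times(r,2r)$, Lemmas \ref{lem:stability} and \ref{lem:basic}(i) give
\begin{equation*}
 L_tW\le-c\kappa\,r^{-2}D(\xi,r)\,m(2r)\,U(\xi,r).
\end{equation*}
Since $U\le CU(\xi,r)$ in $Q_r(\xi)$, Lemma \ref{lem:local}(b) yields $W\ge c\kappa D(\xi,r)m(2r)U$ in $Q_{r/2}(\xi)$. That is,
\begin{equation*}
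 m(r/2)\ge\big(1+c\kappa D(\xi,r)\big)\,m(2r).
\end{equation*}
Iterating along $r_k=4^{-k}R/2$, we get $\sum_kD(\xi,r_k)<\infty$. By Lemma \ref{lem:stability}, this is equivalent to \eqref{eq:dini}.
\end{proof}

\section{Rectifiability}\label{sec:rect}

\subsection{Points of finite defect}

Let $U$ be the escape function of order $s$ of a compact set $E$. We write $b_\ell=\bv_\ell\cdot e_y$. If $|\nabla\ell|=1$, then $b_\ell=-\ell/\sqrt{\ell^2+y^2}$.

\begin{lem}\label{lem:trichotomy}
If \eqref{eq:dini} holds at $\xi$, then $D(\xi,\tau)\to0$ as $\tau\to0$, and $b(\xi,\tau)$ converges to $-1$, $0$ or $1$.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{lem:stability}. Every model satisfies $y\,\partial_yb_\ell=-b_\ell(1-b_\ell^2)$. So, by Lemma \ref{lem:stability}, the function $\beta(\sigma)=b(\xi,e^{-\sigma})\in[-1,1]$ satisfies
\begin{equation*}
 \beta'=\beta(1-\beta^2)+o(1)\qquad\text{as }\sigma\to\infty.
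\end{equation*}
Fix $\eta\in(0,1/2)$. For large $\sigma$, $|\beta|$ increases at a definite rate whenever it lies in $[\eta,1-\eta]$. Hence either $|\beta|<\eta$ for all large $\sigma$, or $|\beta|\ge1-\eta$ for all large $\sigma$. Since $\eta$ is arbitrary and $\beta$ is continuous, the claim follows.
\end{proof}

Let $\F(U)$ be the set of points $\xi$ at which \eqref{eq:dini} holds and $b(\xi,\tau)\to0$. It is a Borel set. It is contained in $\partial E$, since the slope tends to $-1$ outside $E$ and to $1$ in the interior of $E$.

\begin{prop}\label{prop:rect}
The set $\F(U)$ is rectifiable.
\end{prop}

\begin{proof}
Let $\eps>0$ be small, depending on $n$ and $s$. For $\tau_0>0$, let $K$ be the set of $\xi$ such that
\begin{equation*}
 |b(\xi,\tau)|+\sqrt{D(\xi,\tau)}\le\eps\quad\forall\tau\in(0,\tau_0],\qquad\int_0^{\tau_0}D(\xi,\tau)\,\frac{d\tau}\tau\le1.
\end{equation*}
The sets obtained for $\tau_0=1,\frac12,\frac13,\dots$ cover $\F(U)$, so it suffices to prove that $K$ is rectifiable. Define
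\begin{equation*}
 \Sigma_\tau=\{x:b(x,\tau)=0\},\qquad\bw=-\frac{\partial_yb}{|\nabla_xb|^2}\,\nabla_xb\quad\text{where }\nabla_xb\neq0.
\end{equation*}

\smallskip\noindent\textbf{Step 1:} We estimate $\bw$ on $\Sigma_\tau$. Fix $\xi\in K$ and $\tau\le\tau_0$. Let $d=\sqrt{D(\xi,\tau)}$, and let $\ell$ be optimal at $(\xi,\tau)$. Since $|b_\ell(\xi,\tau)|\le2\eps$, the function $\ell$ is nonconstant. We normalize $|\nabla\ell|=1$, and then $|\ell(\xi)|\le C\eps\tau$. By Lemma \ref{lem:stability},
\begin{equation}\label{eq:b-close}
 |b-b_\ell|+\tau|\nabla(b-b_\ell)|+\tau^2|\nabla^2(b-b_\ell)|\le Cd\qquad\text{on }B_{2\tau}(\xi)\times\{\tau\}.
\end{equation}
The intermediate value theorem, applied in the direction $\nabla\ell$, shows that $\Sigma_\tau$ has a point within distance $C\eps\tau$ of $\xi$. Moreover, $\Sigma_\tau\cap B_{2\tau}(\xi)$ lies in the convex set $S=B_{2\tau}(\xi)\cap\{|\ell|\le Cd\tau\}$. On $S\times\{\tau\}$, the formula for $b_\ell$ and \eqref{eq:b-close} give
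\begin{equation*}
 |\nabla_xb|\approx\frac1\tau,\qquad|\partial_yb|\le\frac{Cd}\tau,\qquad|\nabla_x^2b|\le\frac{Cd}{\tau^2}.
\end{equation*}
If $x,x'\in\Sigma_\tau\cap B_{2\tau}(\xi)$, Taylor's formula yields $|\nabla_xb(x,\tau)\cdot(x-x')|\le Cd\,|x-x'|^2/\tau^2$. Therefore
\begin{equation}\label{eq:w}
 |\bw(x,\tau)|\le C\eps,\qquad|\bw(x,\tau)\cdot(x-x')|\le C\,\frac{D(\xi,\tau)}\tau\,|x-x'|^2.
\end{equation}

\smallskip\noindent\textbf{Step 2:} We construct a trajectory issuing from each $\xi\in K$. Take $\tau_j\to0$, and solve $\dot x(\tau)=\bw(x(\tau),\tau)$ for $\tau\ge\tau_j$, starting from a point of $\Sigma_{\tau_j}$ within distance $C\eps\tau_j$ of $\xi$. The function $b(x(\tau),\tau)$ is constant along solutions, so $x(\tau)\in\Sigma_\tau$. By \eqref{eq:w}, $|x(\tau)-\xi|\le C\eps\tau\le\tau/4$, and the solution exists up to $\tau_0$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution $x_\xi$ on $(0,\tau_0]$ with
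\begin{equation*}
 x_\xi(\tau)\in\Sigma_\tau,\qquad|x_\xi(\tau)-\xi|\le\tau/4.
\end{equation*}
We fix one such solution for each $\xi\in K$.

\smallskip\noindent\textbf{Step 3:} We compare two trajectories. Let $\xi,\xi'\in K$ with $0<r=|\xi-\xi'|\le\tau_0$. Then $|x_\xi(r)-x_{\xi'}(r)|\ge r/2$. For $\tau\in[r,\tau_0]$, both $x_\xi(\tau)$ and $x_{\xi'}(\tau)$ lie in $\Sigma_\tau\cap B_{2\tau}(\xi)$. Applying \eqref{eq:w} at each of them,
\begin{equation*}
 \Big|\frac{d}{d\tau}|x_\xi-x_{\xi'}|^2\Big|\le C\,\frac{D(\xi,\tau)}\tau\,|x_\xi-x_{\xi'}|^2 .
\end{equation*}
Gr\"onwall's inequality gives $|x_\xi(\tau_0)-x_{\xi'}(\tau_0)|\ge c\,|\xi-\xi'|$. The points $x_\xi(\tau_0)$ lie on the smooth hypersurface $\Sigma_{\tau_0}\cap\{\nabla_xb(\cdot,\tau_0)\ne0\}$. Hence each subset of $K$ of diameter at most $\tau_0$ is a Lipschitz image of a subset of this hypersurface.
\end{proof}

\begin{lem}\label{lem:tangent}
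Suppose that $E^c$ satisfies the two-sided corkscrew condition near a point $\xi\in\F(U)$. Then there are unit vectors $\nu_\tau$, continuous in $\tau$, such that for each $\eta>0$ and all small $\tau$,
\begin{equation}\label{eq:caps}
 B_\tau(\xi)\cap\{\nu_\tau\cdot(x-\xi)\ge\eta\tau\}\subset E^c,\qquad B_\tau(\xi)\cap\{\nu_\tau\cdot(x-\xi)\le-\eta\tau\}\subset\interior E.
\end{equation}
Moreover, $\Hm$-a.e.\ such $\xi$ is a tangent point of the pair $E^c$, $\interior E$.
\end{lem}

\begin{proof}
For $x$ near $\xi$ and small $y$, Lemma \ref{lem:basic}(ii) and (iv) give
\begin{equation}\label{eq:slopes}
 1+b(x,y)\ge c\quad\text{if }x\in E,\qquad1-b(x,y)\ge c\quad\text{if }x\notin\interior E,
\end{equation}
where $c$ depends on the corkscrew constant. Let $\ell_\tau$ be optimal at $(\xi,\tau)$, with $\nu_\tau\coloneqq\nabla\ell_\tau$ of unit length. Then $\nu_\tau$ is the direction of the horizontal part of $\bv(\xi,\tau)$, so it is continuous in $\tau$. Also, $\ell_\tau(\xi)=o(\tau)$.

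We may assume that $\eta$ is small. By Lemma \ref{lem:stability}, $b-b_{\ell_\tau}\to0$ uniformly on $B_\tau(\xi)\times\{\eta^2\tau\}$ as $\tau\to0$. So, for small $\tau$, we have $1+b(x,\eta^2\tau)\le3\eta^2$ on the first cap in \eqref{eq:caps}, and $1-b(x,\eta^2\tau)\le3\eta^2$ on the second. By \eqref{eq:slopes}, this proves \eqref{eq:caps}.

By Proposition \ref{prop:rect}, a.e.\ $\xi\in\F(U)$ is a density point of $\F(U)\cap\Sigma$ in some $C^1$ hypersurface $\Sigma$. Since $\F(U)\subset\partial E$ avoids both caps, every limit point of $\nu_\tau$ is normal to $\Sigma$ at $\xi$. By continuity, $\nu_\tau$ converges. Then \eqref{eq:caps} shows that $\xi$ is a tangent point.
\end{proof}

\subsection{The converse to Dahlberg's theorem}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
(a) By Theorem \ref{thm:mono}, condition \eqref{eq:two-orders} for $t=1$ implies the same condition for every $t\in(s,1)$. So we may assume $t<1$. Let $U_s$ and $U_t$ be the escape functions of $E=\iota(\Omega^c)\cup\{x_0\}$, and let $D$ and $b$ be the defect and the slope of $U_s$. Let $\xi$ be a thick point satisfying \eqref{eq:two-orders}.

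We apply Proposition \ref{prop:gain} at $\iota\xi$ with $U=U_t$ and $V=U_s^{t/s}$. The differential inequality follows from Lemma \ref{lem:super}, since $1-|\bv|^2\ge D$. We have $m\ge1$ by \eqref{eq:mono-ext}. Moreover, $m$ is bounded by \eqref{eq:two-orders} and \eqref{eq:kelvin}, because $V/U$ is continuous up to $\{y=0\}$ outside $E$. So \eqref{eq:dini} holds at $\iota\xi$.

Thickness is preserved by $\iota$. By Lemma \ref{lem:basic}(ii) and (iv), it prevents $b(\iota\xi,\tau)$ from converging to $-1$ or to $1$. By Lemma \ref{lem:trichotomy}, $\iota\xi\in\F(U_s)$, and Proposition \ref{prop:rect} concludes the proof.

\smallskip
(b) Countably many balls $B_{R/4}(\xi_0)$ with $x^\pm\notin B_{4R}(\xi_0)$ cover $\partial\Omega^+\cap\partial\Omega^-$. Fix one of them, let $U^\pm$ be as in \eqref{eq:product}, and let $\xi\in B_{R/4}(\xi_0)$ satisfy \eqref{eq:two-phases}. By \eqref{eq:green} and \eqref{eq:product}, there are $r_j\to0$ such that $U^\pm(\xi,r_j)\ge cr_j^s$ for both signs, with $c>0$ depending on $\xi$. The product bound in \eqref{eq:product} then gives
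\begin{equation}\label{eq:both}
 U^+(\xi,r_j)\approx U^-(\xi,r_j)\approx r_j^s.
\end{equation}

We apply Proposition \ref{prop:gain} in $Q_{R/4}(\xi)$ with $U=U^+$, $V=y^{2s}/U^-$, and $D$ the defect of $U^-$. By Lemmas \ref{lem:super} and \ref{lem:product}, $V$ is a supersolution with the required differential inequality. We have $m(R/4)>0$ by \eqref{eq:product}. Since $m$ is monotone, it is bounded by \eqref{eq:both}. So \eqref{eq:dini} holds for $U^-$. The slope $b$ of $U^-$ satisfies
\begin{equation*}
 \tau\,\partial_\tau\log\frac{U^-(\xi,\tau)}{\tau^s}=s\,b(\xi,\tau),
\end{equation*}
so \eqref{eq:both} prevents it from converging to $\pm1$. Hence $\xi\in\F(U^-)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Clearly (b) implies (c). If (c) or (d) holds, the previous proof places $\xi$ or $\iota\xi$ in $\F(U)$ for one of countably many escape functions $U$. Near that point, the pair $E^c$, $\interior E$ coincides with the pair $\Omega^\pm$, in some order, or with its image under $\iota$. By Lemma \ref{lem:tangent}, a.e.\ such $\xi$ is a tangent point.

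It remains to deduce (b) and (d) at a.e.\ tangent point. Each tangent point is the vertex of a truncated cone in $\Omega^+$. We group the points according to rational approximations of these cones and take unions of cones, as in \cite[Chapter VII]{Ste70}. This gives countably many bounded Lipschitz domains $O_j\subset\Omega^+\setminus\{x^+\}$ whose boundaries cover all tangent points.

Let $G^j$ be the classical Green function of $O_j$ with some fixed pole, and let $A_r(\xi)\in O_j$ be a corkscrew point at distance $r$ from $\xi\in\partial O_j$. The harmonic measure of $B_r(\xi)$ in $O_j$ is comparable to $r^{n-2}G^j(A_r(\xi))$ \cite{Ken94}, and it has a positive density a.e.\ by \cite{Dah77}. So, for a.e.\ $\xi\in\partial O_j$, we have $G^j(A_r(\xi))\gtrsim r$ as $r\to0$. Here and below, constants may depend on $\xi$.

For every $\sigma\in(0,1)$, the function $|x-x^+|^{2-n}(g_\sigma^+)^{1/\sigma}$ is positive and superharmonic in $O_j$, by Theorem \ref{thm:mono}. It therefore dominates a positive multiple of $G^j$ away from the pole of $G^j$. Using \eqref{eq:green}, we get
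\begin{equation*}
 r^\sigma\lesssim G_\sigma^+(A_r(\xi))\lesssim\G_\sigma^+(\xi,r).
\end{equation*}
In the same way, $\G_\sigma^-(\xi,r)\gtrsim r^\sigma$ at a.e.\ tangent point. By \eqref{eq:product}, all these quantities are then comparable to $r^\sigma$. Taking $\sigma=s$ and using \eqref{eq:green} gives (b). Taking $\sigma=s$ and $\sigma=t$ along the points $A_r(\xi)$ gives (d).
\end{proof}

\section{Proofs of the corollaries and the example}\label{sec:last}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
Fix $x,x_0\in\Gamma$. By the boundary Harnack principle \cite{BKK08}, $G_s(rx)\approx r^{\gamma_s}$ as $r\to0$. Hence Theorem \ref{thm:mono} gives $\gamma_s/s\le\gamma_t/t$ for $s<t$. If equality holds, then the vertex is a thick point satisfying \eqref{eq:two-orders}. By the proof of Theorem \ref{thm:converse}(a), its image under $\iota$ belongs to $\F(U_s)$. Then \eqref{eq:caps} shows that every blow-up of $\Gamma$ at the vertex is a half-space. Since $\Gamma$ is a cone, it is a half-space.
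\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hopf}]
By \cite{Wol93}, $\omega_1$ is concentrated on a set of $\sigma$-finite length. Therefore $\limsup_{r\to0}\omega_1(B_r(\xi))/r>0$ for $\omega_1$-a.e.\ $\xi$. By \eqref{eq:classical}, which also holds in the plane, $\limsup_{x\to\xi}G_1(x)/|x-\xi|>0$ at such points. We conclude by Remark \ref{rmk:plane}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Fix $\gamma$ with $\max\{0,2s-1\}<\gamma<s$, and let $\lambda>0$ be small. The \emph{children} of a closed interval $I$ are the four closed intervals of length $\lambda|I|$ centered at the relative positions $\frac18,\frac38,\frac58,\frac78$ of $I$. Starting from $[1,2]$, we obtain a tree of intervals. For each interval of the tree, color its open right half white and its open left half black, leaving out the children. Let $\Omega^+$ and $\Omega^-$ be the sets of $x\in\R^n$ for which $|x|$ is white and black, respectively. They are disjoint and open. Let $U^\pm$ be the escape functions of $E^\pm=\overline{B_2}\setminus\Omega^\pm$, which are radial in $x$. For an interval $I$ with center $a_I$, set $U^\pm(I)=U^\pm(a_Ie_1,|I|)$.

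\smallskip\noindent\textbf{Step 1:} Let $I\ne[1,2]$ be in the tree, and let $J$ be a child of $I$. We claim that, with constants independent of $\lambda$,
\begin{equation}\label{eq:children}
 \frac{U^+(J)}{U^+(I)}\ge c\,\lambda^\gamma\quad\text{if $J$ is in the right half},\qquad\frac{U^+(J)}{U^+(I)}\le C\,\lambda^{2s-\gamma}\quad\text{if $J$ is in the left half}.
\end{equation}
Suppose that $J$ is in the right half. Let $d=((|x|-a_J)^2+y^2)^{1/2}$ and $T=\{X\in\HH:|J|<d<|I|/16\}$. In $T$,
\begin{equation*}
 L_s\,d^\gamma=\gamma\,d^{\gamma-2}\Big(\gamma+1-2s+(n-1)\frac{|x|-a_J}{|x|}\Big)\ge0,
\end{equation*}
provided that $\lambda$ is small, since $|I|\le\lambda$. The base of $T$ lies in $\Omega^+$, where $U^+$ is even. On $\{d=|I|/16\}$ we have $U^+\ge cU^+(I)$. Indeed, this follows from Lemma \ref{lem:basic}(i) where $y\ge|I|/32$. At the other points $\dist(x,E^+)\ge|I|/32$, and we use Lemma \ref{lem:basic}(iii). So Lemma \ref{lem:max} gives
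\begin{equation*}
 U^+\ge c\,U^+(I)\,\frac{d^\gamma-|J|^\gamma}{|I|^\gamma}\qquad\text{in }T.
\end{equation*}
Evaluating at $(a_Je_1,2|J|)$ proves the first bound in \eqref{eq:children}.

If $J$ is in the left half, the same argument gives $U^-(J)\ge c\lambda^\gamma U^-(I)$. By Lemma \ref{lem:product}, $U^+(J)U^-(J)\le C\lambda^{2s}U^+(I)U^-(I)$. This proves the second bound.

\smallskip\noindent\textbf{Step 2:} Let $h(I)=U^+(I)/|I|^s$. Since $\gamma<s<2s-\gamma$, we can fix $\lambda$ so that $h(J)\ge h(I)$ for the right children of $I$ and $h(J)\le h(I)$ for the left children. From now on, constants may depend on $\lambda$. In both cases $h(J)\approx h(I)$, by Lemma \ref{lem:basic}(i).

Start from a child $I_1$ of $[1,2]$. At each selected interval $I$, select its two right children if $h(I)\le h(I_1)$, and its two left children otherwise. By induction, $h\approx h(I_1)$ on all selected intervals. These intervals define a Cantor set $A$ of dimension $\log2/\log(1/\lambda)>0$. The compact set $K'=\{x:|x|\in A\}$ therefore has dimension greater than $n-1$. For $\xi\in K'$ and small $r$, we have $U^+(\xi,r)\approx r^s$, and $B_r(\xi)$ contains balls of radius comparable to $r$ in both $\Omega^+$ and $\Omega^-$. By Lemma \ref{lem:basic}(ii), the equilibrium measure of $E^+$ gives $B_r(\xi)$ a mass comparable to $r^{n-s}$.

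Finally, let $\iota$ be the inversion at $x_0=0$. By \eqref{eq:kelvin}, the sets $\Omega=B_{1/2}\cup\iota(\Omega^+)$ and $K=\iota(K')$ have the required properties.
\end{proof}

\begin{thebibliography}{AMTV19}
\small

\bibitem[AHM+16]{AHM16} J.~Azzam, S.~Hofmann, J.~M.~Martell, S.~Mayboroda, M.~Mourgoglou, X.~Tolsa, and A.~Volberg. Rectifiability of harmonic measure. \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem[AKN22]{AKN22} M.~Allen, D.~Kriventsov, and R.~Neumayer. Rectifiability and uniqueness of blow-ups for points with positive Alt--Caffarelli--Friedman limit. Preprint, 2022.

\bibitem[AMT17]{AMT17} J.~Azzam, M.~Mourgoglou, and X.~Tolsa. Mutual absolute continuity of interior and exterior harmonic measure implies rectifiability. \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem[AMTV19]{AMTV19} J.~Azzam, M.~Mourgoglou, X.~Tolsa, and A.~Volberg. On a two-phase problem for harmonic measure in general domains. \emph{Amer. J. Math.} 141 (2019).

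\bibitem[BB04]{BB04} R.~Ba\~nuelos and K.~Bogdan. Symmetric stable processes in cones. \emph{Potential Anal.} 21 (2004).

\bibitem[BCGJ89]{BCGJ89} C.~J.~Bishop, L.~Carleson, J.~B.~Garnett, and P.~W.~Jones. Harmonic measures supported on curves. \emph{Pacific J. Math.} 138 (1989).

\bibitem[BKK08]{BKK08} K.~Bogdan, T.~Kulczycki, and M.~Kwa\'snicki. Estimates and structure of $\alpha$-harmonic functions. \emph{Probab. Theory Related Fields} 140 (2008).

\bibitem[CFR26]{CFR26} R.~Colombo, X.~Fern\'andez-Real, and X.~Ros-Oton. The fractional Laplacian in Lipschitz domains: Dahlberg's theorem and $L^2$-solvability. arXiv:2607.14909.

\bibitem[ChS05]{ChS05} Z.-Q.~Chen and R.~Song. Two-sided eigenvalue estimates for subordinate processes in domains. \emph{J. Funct. Anal.} 226 (2005).

\bibitem[CS07]{CS07} L.~Caffarelli and L.~Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations} 32 (2007).

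\bibitem[CSS08]{CSS08} L.~Caffarelli, S.~Salsa, and L.~Silvestre. Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian. \emph{Invent. Math.} 171 (2008).

\bibitem[Dah77]{Dah77} B.~E.~J.~Dahlberg. Estimates of harmonic measure. \emph{Arch. Rational Mech. Anal.} 65 (1977).

\bibitem[DFGP26]{DFGP26} N.~De~Nitti, X.~Fern\'andez-Real, F.~Grube, and H.~Prasad. Superharmonicity of the fractional ground state. arXiv:2608.11686.

\bibitem[DT12]{DT12} G.~David and T.~Toro. Reifenberg parameterizations for sets with holes. \emph{Mem. Amer. Math. Soc.} 215 (2012).

\bibitem[FTV23]{FTV23} I.~Fleschler, X.~Tolsa, and M.~Villa. Carleson's $\eps^2$ conjecture in higher dimensions. arXiv:2310.12316.

\bibitem[Ken94]{Ken94} C.~E.~Kenig. \emph{Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems}. Amer. Math. Soc., 1994.

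\bibitem[Lan72]{Lan72} N.~S.~Landkof. \emph{Foundations of Modern Potential Theory}. Springer, 1972.

\bibitem[LY86]{LY86} P.~Li and S.-T.~Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986).

\bibitem[MY26a]{MY26a} W.~Ma and S.~Yang. Optimal global Sobolev estimates for fractional Dirichlet problems in bounded Lipschitz domains. arXiv:2610.05753.

\bibitem[MY26b]{MY26b} W.~Ma and S.~Yang. Solvability of $L^2$-Neumann problems for fractional Laplace equations on bounded Lipschitz domains. arXiv:2611.15103.

\bibitem[Ste70]{Ste70} E.~M.~Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton Univ. Press, 1970.

\bibitem[Tor95]{Tor95} T.~Toro. Geometric conditions and existence of bi-Lipschitz parameterizations. \emph{Duke Math. J.} 77 (1995).

\bibitem[TTV18]{TTV18} S.~Terracini, G.~Tortone, and S.~Vita. On $s$-harmonic functions on cones. \emph{Anal. PDE} 11 (2018).

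\bibitem[TVZ14]{TVZ14} S.~Terracini, G.~Verzini, and A.~Zilio. Uniform H\"older regularity with small exponent in competition-fractional diffusion systems. \emph{Discrete Contin. Dyn. Syst.} 34 (2014).

\bibitem[Wol93]{Wol93} T.~H.~Wolff. Plane harmonic measures live on sets of $\sigma$-finite length. \emph{Ark. Mat.} 31 (1993).

\end{thebibliography}

\end{document}
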